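\documentclass[peerreview,a4paper,12pt]{IEEEtran}

\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{mydef}{Definition}
\newtheorem{myprop}{Proposition}
\newtheorem{mythe}{Theorem}
\newtheorem{mylem}{Lemma}
\newtheorem{myrem}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}
\sloppy

\title{Efficient Decoding of Polar Codes for Arbitrary Classical-Quantum Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that polar codes can be decoded efficiently on every classical-quantum (cq) channel. Let the input alphabet carry any Abelian group operation, let $k$ be the output dimension, and fix $\beta<\frac12$. Once the blocklength $N=2^n$ exceeds a polynomial in $1/\delta$, there is a polar code whose rate is within $\delta$ of the symmetric Holevo information and whose quantum successive cancellation decoder uses $N\cdot\mathrm{poly}(k,1/\delta,\log N)$ gates and fails with probability less than $2^{-N^\beta}$. The output states may be mixed and need not commute. With larger kernels we obtain, for all $\beta,\gamma>0$ with $\beta+2\gamma<1$, codes within $N^{-\gamma}$ of the Holevo capacity that have error probability at most $2^{-N^\beta}$ and a decoder of polynomial size. For channels of positive dispersion, no code can do this when $\beta+2\gamma>1$.
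\end{abstract}

\section{Introduction}

On classical channels, polar codes reach capacity with $O(N\log N)$ encoding and decoding \cite{Arikan}, and their error probability is below $2^{-N^\beta}$ for every $\beta<\frac12$ \cite{AT}. A blocklength polynomial in the inverse of the gap to capacity suffices \cite{GX,HAU,GV,BGNRS}. Large kernels bring the degree of this polynomial arbitrarily close to two \cite{GRY}. More generally, they give gap $N^{-\gamma}$ and error probability $2^{-N^\beta}$ whenever $\beta+2\gamma<1$ \cite{WD}.

Wilde and Guha \cite{WG} extended polar coding to binary-input classical-quantum (cq) channels. Nasser and Renes \cite{NR} treated every input alphabet and every Abelian group operation on it. Their main theorem gives rates approaching the symmetric Holevo information, an $O(N\log N)$ encoder, and error probability $2^{-N^\beta}$. It bounds neither the size of the decoder nor the blocklength needed for a given gap, and efficient decoding is listed there as an open problem (see also \cite{WLH}).

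Efficient decoders have since been found for special channels. Belief propagation with quantum messages handles symmetric channels with pure outputs \cite{Renes,PR,MP}. The recent capacity-achieving scheme of \cite{MPPR} relies on cq-channels whose outputs commute or are heralded mixtures of pure states. A variant for mixed outputs is efficient, but loses rate in general \cite{MBP}. The general algorithm for the pretty good measurement \cite{GLMQW} has a cost that can be exponential in $N$. Concatenating a short inner code with a classical outer code still leaves a cost exponential in the inverse gap. Concerning the blocklength, Hirche and Reeb \cite{HR} proved a sub-exponential bound for binary inputs, and a polynomial bound conditional on a conjectured entropy inequality.

In this paper, we solve both problems for all cq-channels. We decode the codes of \cite{NR} with circuits of polynomial size, and we prove a polynomial blocklength bound for every Abelian group. Our main result, Theorem \ref{theMain}, combines a polynomial blocklength with a decoder of nearly linear size. We then obtain the whole range $\beta+2\gamma<1$, relative to the Holevo capacity, with a decoder of polynomial size.

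The difficulty is that the outputs of the synthetic channels have exponentially small eigenvalues, spread over many scales. We represent them exactly in the form $D\Lambda_xD$, where $D$ is a known diagonal matrix that carries the scales and $\Lambda_x$ is a bounded matrix given by a circuit. One number, the weight, measures how much $D$ overestimates the scales. A polarization step roughly squares the weight. We show that a constant number of calls to the existing circuits brings it back below a constant, with no approximation. After $\log_2N$ steps, the circuits therefore have polynomial size.

Section II collects notation and standard tools, and Section III describes the polarization process. Section IV constructs measurement circuits for the synthetic channels. Section V shows that polarization is polynomially fast. The codes and their decoders are given in Section VI, and large kernels are treated in Section VII.

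\section{Preliminaries}

Let $G$ be an Abelian group of order $q\geq2$, and let $W:x\in G\longrightarrow\rho_x$ be a cq-channel with outputs of dimension $k\geq2$. We write $I(W)$ for the mutual information between a uniform input and the output, and $C(W)$ for its maximum over all input distributions. Logarithms are natural unless a base is shown. Implied constants may depend on $q$, on the kernel size $\ell$ and on fixed exponents such as $\beta$. They never depend on $W$ or $k$.

A \emph{source} is a family $\omega=(\omega_x)_{x\in G}$ of positive semi-definite operators on a system $B$, with total trace one. It represents the state $\sum_x\ket x\bra x^X\otimes\omega_x^B$. Unless another input distribution is specified, we identify $W$ with the source $\omega_x=\rho_x/q$. Let $h(\omega)=H(X|B)$, and let $\mathbb P_e(\omega)$ be the least probability of error in guessing $X$ from $B$. For a subgroup $H$, the source $\omega[H]$ on $G/H$ is obtained by summing $\omega_x$ over each coset.

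The fidelity $F(A,A')=\|\sqrt A\sqrt{A'}\|_1$ is multiplicative under tensor products and additive under direct sums. It is also subadditive in each argument \cite[App.~C]{NR}. For $d\in G$ and a character $\chi$ of $G$, define
$$F_d(\omega)=\sum_xF(\omega_x,\omega_{x+d}),\qquad \Phi_\chi(\omega)=\Big\|\sum_x\chi(x)\omega_x\Big\|_1.$$
Both lie in $[0,1]$. Let $H^\perp$ be the group of characters that are trivial on $H$, and put
$$a_H(\omega)=\max_{d\notin H}F_d(\omega),\qquad b_H(\omega)=\max_{\chi\notin H^\perp}\Phi_\chi(\omega),$$
where an empty maximum is zero. A small $a_H$ means that $B$ reveals the coset of $X$. A small $b_H$ means that, given $B$, the input is almost uniform within its coset.

\begin{myprop}
\label{propBasic}
Let $\overline\omega_x=\frac1{|H|}\sum_{d\in H}\omega_{x+d}$. We have:
\begin{itemize}
\item[(i)] $\mathbb P_e(\omega[H])\leq q\,a_H(\omega)$.
\item[(ii)] $a_{\{0\}}(\omega)\leq2\sqrt{\mathbb P_e(\omega)}$.
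\item[(iii)] $\sum_x\|\omega_x-\overline\omega_x\|_1\leq q\,b_H(\omega)$ and $h(\omega)\geq\log|H|-O\big(\sqrt{b_H(\omega)}\big)$.
\end{itemize}
\end{myprop}
\begin{proof}
See Appendix \ref{appBasic}.
\end{proof}

\subsection{Circuits and block encodings}

Circuits consist of arbitrary one- and two-qubit gates. All systems, including classical symbols, are stored in qubits. An operator $X$ between two registers \emph{has cost $T$} if $X=(\bra0\otimes I)U(\ket0\otimes I)$ for a unitary circuit $U$ with at most $T$ qubits and $T$ gates. The two all-zero registers may have different sizes. Note that this is an exact equality, and that it forces $\|X\|\leq1$. We use the following standard rules \cite{GSLW}.
\begin{itemize}
\item[(B1)] Adjoints, products and tensor products of a bounded number of operators of cost $T$ have cost $O(T)$. A combination $\sum_{j=1}^mc_jX_j$ of such operators with $\sum_j|c_j|\leq1$ has cost $O(m^{O(1)}T)$.
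\item[(B2)] Every contraction between registers of dimension at most $m$ has cost $m^{O(1)}$.
\item[(B3)] Let $X=\sum_i\sigma_i\ket{u_i}\bra{v_i}$ be a singular value decomposition of an operator of cost $T$. Let $f$ be a real polynomial of degree $m\geq1$ with $|f|\leq1$ on $[-1,1]$. If $f$ is even, then $f(\sqrt{X^\dagger X})$ has cost $O(mT)$. If $f$ is odd, then $\sum_if(\sigma_i)\ket{u_i}\bra{v_i}$ has cost $O(mT)$.
\end{itemize}
By Jackson's approximation theorem, (B3) extends to any odd function $f:[-1,1]\to[-1,1]$ with Lipschitz constant $\lambda\geq1$, with error $\eta$ in operator norm and cost $O(\lambda T/\eta)$.

\subsection{Sequential measurements}

A \emph{measurement circuit} is a unitary circuit on a system and fresh ancillas, followed by reading an answer register. To run it \emph{gently} is to run it, read the answer, and run it backwards. This is a projective measurement on the system and the ancillas. For a state $\rho$ and projections $\Pi_1,\ldots,\Pi_r$, Gao \cite{Gao} proved that
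\begin{equation}
\label{eqUnion}
1-\Tr(\Pi_r\cdots\Pi_1\rho\,\Pi_1\cdots\Pi_r)\leq4\sum_{i=1}^r\big(1-\Tr(\Pi_i\rho)\big).
\end{equation}
Hence, if several circuits are run gently one after another, the probability that some answer is wrong is at most four times the sum of their individual error probabilities.

\section{Polarization process}

A \emph{kernel} is an $\ell\times\ell$ matrix $K$ that is invertible over $\mathbb Z/q\mathbb Z$, where $\ell\geq2$. It acts on $G^\ell$ and on every $(G/H)^\ell$. It turns a source $\omega$ into the $\ell$ sources
\begin{equation}
\label{eqChild}
\omega^{(i)}_z=\sum_{u\in G^\ell:\,u_i=z}\ket{u_{<i}}\bra{u_{<i}}\otimes\bigotimes_{j=1}^\ell\omega_{(Ku)_j},\qquad1\leq i\leq\ell.
\end{equation}
Ar{\i}kan's kernel is $K(u_1,u_2)=(u_1+u_2,u_2)$. For this kernel we write $-,+$ for $i=1,2$, and \eqref{eqChild} gives the channels $W^-,W^+$ of \cite{NR}.

The partial distance $\Delta_i(K)$ is the least number of coordinates of $Ku$ outside $H$, over all subgroups $H\neq G$ and all $u$ with $u_1,\ldots,u_{i-1}\in H$ and $u_i\notin H$. For Ar{\i}kan's kernel, $\Delta_-=1$ and $\Delta_+=2$. When $q$ is prime, we also let $\Delta_i^\perp(K)$ be the least number of nontrivial coordinates of $\psi\circ K^{-1}$, over all characters $\psi=(\psi_1,\ldots,\psi_\ell)$ of $G^\ell$ with $\psi_i\neq1$ and $\psi_{i+1}=\cdots=\psi_\ell=1$.

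\begin{myprop}
\label{propStep}
We have:
\begin{itemize}
\item[(i)] For Ar{\i}kan's kernel and every subgroup $H$,
\begin{align*}
a_H(W)\leq a_H(W^-)&\leq q\,a_H(W),& a_H(W^+)&=a_H(W)^2,\\
b_H(W^+)&\leq q\,b_H(W),& b_H(W^-)&\leq b_H(W)^2.
\end{align*}
\item[(ii)] Let $q$ be prime, and write $a=a_{\{0\}}$ and $b=b_G$. For every source and kernel,
$$a(\omega^{(i)})\leq\big(2q\ell\,a(\omega)\big)^{\Delta_i(K)},\qquad b(\omega^{(i)})\leq\big(2q\ell\,b(\omega)\big)^{\Delta_i^\perp(K)}.$$
\end{itemize}
\end{myprop}
\begin{proof}
See Appendix \ref{appStep}.
\end{proof}

Let $N=\ell^n$. For each string $r$ over $\{1,\ldots,\ell\}$ of length less than $n$, fix a kernel $K_r$. Put $\omega^\emptyset=\omega$, and obtain $\omega^{(r,i)}$ from $\omega^r$ by \eqref{eqChild} with the kernel $K_r$. Strings of equal length are ordered lexicographically.

Take $N$ independent copies $X_1B_1,\ldots,X_NB_N$ of $\omega$, and put $U^\emptyset=(X_1,\ldots,X_N)$. Given the sequence $U^r$, cut it into consecutive groups of $\ell$ symbols and apply $K_r^{-1}$ to each group. The $i$-th coordinates of the results form the sequence $U^{(r,i)}$. If $|s|=n$, then $U^s$ is a single symbol.

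\begin{myrem}
\label{remBlocks}
Let $|r|=t$, and cut the $N$ positions into consecutive \emph{blocks} of length $\ell^t$. The following facts follow from the recursion.
\begin{itemize}
\item The symbol $U_j^r$ is a function of the inputs in block $j$. Different blocks are independent.
\item The source $\omega^r$ describes $U_j^r$ together with the outputs of block $j$ and the symbols $(U_j^{r'})_{r'<r}$. This holds up to an invertible linear change of these classical symbols, computable in $O(t\ell^t)$ operations.
\item If $|s|=n$ and $r$ is a prefix of $s$, then $(U^{s'})_{s'<s}$ determines $U^{r'}$ for all $r'<r$.
\item By the chain rule, the average of $h(\omega^r)$ over $|r|=t$ is $h(\omega)$.
\end{itemize}
\end{myrem}

For $|s|=n$ define $\Delta(s,t)=\prod_{j=t+1}^n\Delta_{s_j}(K_{s_1\ldots s_{j-1}})$, and define $\Delta^\perp(s,t)$ in the same way. The next lemma lets us measure at depth $t$ and finish classically.

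\begin{mylem}
\label{lemOuter}
Let $|s|=n$, let $r$ be its prefix of length $t$, and let $m=\ell^{n-t}$. Suppose that we have estimates of $U_1^r,\ldots,U_m^r$ modulo $H$, whose error events are independent and each have probability at most $\epsilon\leq1/N$. From these and $(U^{s'})_{s'<s}$, one can estimate $U^s\bmod H$ with error probability at most $(N\epsilon)^{\Delta(s,t)/2}$. Doing so for all $s$ with prefix $r$, in order, takes $O(m\log N)$ operations on integers of $O(\log N)$ bits.
\end{mylem}
\begin{proof}
Consider the candidates in $(G/H)^m$ for $U^r\bmod H$ that agree with the known symbols. Choose one closest to the estimates in Hamming distance, and output the value of $U^s\bmod H$ that it gives.

Suppose that two candidates give different values. Their sequences with index $(s_1,\ldots,s_{j-1},i)$ agree whenever $j>t$ and $i<s_j$. So if their sequences with index $s_1\ldots s_j$ differ in $w$ places, those with index $s_1\ldots s_{j-1}$ differ in at least $w\Delta_{s_j}(K_{s_1\ldots s_{j-1}})$ places. The candidates therefore differ in at least $\Delta=\Delta(s,t)$ places. A wrong output requires at least $\lceil\Delta/2\rceil$ wrong estimates, which has probability at most $(m\epsilon)^{\lceil\Delta/2\rceil}$.

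The minimization is carried out by the classical successive cancellation recursion \cite{Arikan}, with sums and products replaced by minima and sums.
\end{proof}

\section{Measuring the synthetic channels}

The aim of this section is the following theorem. It holds for every choice of kernels.

\begin{mythe}
\label{theMeasure}
Let $\omega$ be a source of dimension $k$, let $|r|=t$, let $H$ be a subgroup, and let $0<\epsilon<1$. There is a measurement circuit of size $(\ell^tk/\epsilon)^{O(1)}$ that guesses the symbol of $\omega^r[H]$ with error probability at most $2\,\mathbb P_e(\omega^r[H])+\epsilon$.
\end{mythe}

We first define the representation that is carried along the recursion. Let $S$ be a diagonal operator with integer entries, which we call \emph{labels}. Let $P_v$ be the projection onto label $v$, and put $D=2^{-S}$. For a Hermitian operator $\Lambda$, define
$$\Lambda^{[d]}=\sum_vP_{v-d}\Lambda P_v,\qquad Z(\Lambda)=\sum_{d\geq0}(1+d)\ket d\otimes\Lambda^{[d]}.$$
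Thus $\Lambda^{[d]}$ is the part of $\Lambda$ that lowers the label by $d$, and $\Lambda^{[-d]}=(\Lambda^{[d]})^\dagger$. If $\|S\|\leq L$, the register $\ket d$ only needs the values $0,\ldots,2L$.

\begin{mydef}
Let $L\geq2$ and $M\geq1$. A $(T,L,M)$-\emph{frame} for $\omega$ consists of an isometry $V$ from $B$ to a register, a label operator $S$ on this register, and operators $\Lambda_x$, such that:
\begin{itemize}
\item $V\omega_xV^\dagger=D\Lambda_xD$ for every $x\in G$.
\item $V$ and every $Z(\Lambda_x)$ have cost $T$.
\item $\|S\|\leq L$, and the label of a basis state is computed by a reversible circuit of size $T$.
\item The \emph{weight} $\Tr(V^\dagger D^2V)$ is at most $M$.
\end{itemize}
\end{mydef}

Since $D$ is invertible, $\Lambda_x\geq0$. Moreover,
$$\Lambda_x=\Big(\sum_{d\geq0}\frac{\bra d}{1+d}\otimes I\Big)Z(\Lambda_x)+Z(\Lambda_x)^\dagger\Big(\sum_{d\geq1}\frac{\ket d}{1+d}\otimes I\Big).$$
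The two vectors here have norms less than $1.3$ and $1$. It follows that
\begin{equation}
\label{eqLambda}
0\leq\Lambda_x\leq3I,\qquad\text{and $\Lambda_x/3$ has cost }O(T)+L^{O(1)}.
\end{equation}

\begin{mylem}
\label{lemCombine}
If $\omega$ has a $(T,L,M)$-frame, then each $\omega^{(i)}$ has a frame with parameters $\big(O(T)+L^{O(1)},\ \ell L+O(1),\ O(M^\ell)\big)$.
\end{mylem}
\begin{proof}
See Appendix \ref{appCombine}.
\end{proof}

Iterating this lemma alone would make the weight exponential in $N$. The next lemma, which is the main step of the paper, reduces the weight again.

\begin{mylem}
\label{lemCompress}
There is a constant $M_*$, depending only on $q$, such that a source with a $(T,L,M)$-frame also has a frame with parameters $\big(O(T)+L^{O(1)},\ L+16,\ (M+M_*)/2\big)$.
\end{mylem}
\begin{proof}
We test coherently whether all the operators $Z(\Lambda_x)$ are small. We shrink $D$ where they are, and enlarge it elsewhere.

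\emph{The test.} The operator $Z=q^{-1/2}\sum_x\ket x\otimes Z(\Lambda_x)$ has cost $O(T)$: prepare a uniform superposition of $x$ and run the corresponding circuit. The operator
$$Z^\dagger Z=\frac1q\sum_x\sum_{d\geq0}(1+d)^2(\Lambda_x^{[d]})^\dagger\Lambda_x^{[d]}$$
commutes with $S$. Let $m$ be the least odd integer with $m\geq2^{24}\sqrt q$. Define an even polynomial $p$ of degree $m-1$ by
$$p(\sin\theta)=\frac{\sin m\theta}{m\sin\theta}=\frac1m\sum_{|j|\leq(m-1)/2}\cos2j\theta.$$
For $|y|\leq1$ we have $|p(y)|\leq1$ and $|my\,p(y)|\leq1$. Since $|\sin j\theta|\leq|j\sin\theta|$, we also have
\begin{equation}
\label{eqPoly}
1-p(y)^2\leq2(1-p(y))\leq m^2y^2.
\end{equation}
Put $Q=p(\sqrt{Z^\dagger Z})$, which commutes with $S$. By (B3), both $Q$ and $mZQ$ have cost $O(T)$. Hence so does $2^{24}Z(\Lambda_x)Q$ for every $x$.

\emph{The new frame.} Let $U$ be the isometry that writes the label into a fresh register and then runs the circuit for $Q$ with fresh ancillas. Write $U=U_0+U_1$, where $U_0$ is the part in which these ancillas end in the all-zero state. Since $Q$ commutes with $S$, we have $U_0=CQ$, where the isometry $C$ writes the label and appends zeros. Therefore
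$$U_0^\dagger U_0=Q^2,\qquad U_1^\dagger U_1=I-Q^2,\qquad U_0^\dagger U_1=0.$$
The operators $C,U,U_0,U_1$ all have cost $O(T)$.

Let $e_0=8$ and $e_1=-16$. The new label $S'$ is the stored label, read as an integer in $[-L,L]$, plus $e_0$ if the ancillas are all zero and plus $e_1$ otherwise. Then $S'U_j=U_j(S+e_j)$, and so $U_jD=2^{e_j}D'U_j$ for $D'=2^{-S'}$. Define
$$V'=UV,\qquad\Lambda_x'=\sum_{i,j\in\{0,1\}}2^{e_i+e_j}U_i\Lambda_xU_j^\dagger.$$
These satisfy $V'\omega_xV'^\dagger=D'\Lambda_x'D'$.

\emph{The cost of $Z(\Lambda_x')$.} Fix $x$ and put $Y_j=2^{16+e_j}Z(\Lambda_x)U_j^\dagger$. Then $Y_0=2^{24}Z(\Lambda_x)QC^\dagger$ and $Y_1=Z(\Lambda_x)U_1^\dagger$, so both have cost $O(T)$.

Fix $i,j$. The operator $U_i\Lambda_x^{[d]}U_j^\dagger$ lowers the new label by $d'=d+e_j-e_i$. The terms of $Z(\Lambda_x')$ with $d\geq0$ add up to
$$2^{e_i-16}(E\otimes U_i)Y_j,\qquad E=\sum_{d\geq0,\ d'\geq0}\frac{1+d'}{1+d}\ket{d'}\bra d.$$
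The terms with $d<0$ add up to
$$2^{e_j-16}(I\otimes Y_i^\dagger)(E'\otimes U_j^\dagger),\qquad E'=\sum_{d<0,\ d'\geq0}\frac{1+d'}{1-d}\ket{d'}\ket{-d}.$$
Since $|e_j-e_i|\leq24$, both $E$ and $E'$ have norm at most $25$. By (B2), each of these expressions is $25\cdot2^{-8}$ times an operator of cost $O(T)+L^{O(1)}$. There are eight expressions in all, and $8\cdot25\cdot2^{-8}<1$. By (B1), $Z(\Lambda_x')$ has cost $O(T)+L^{O(1)}$.

\emph{The weight.} We have
\begin{align*}
\Tr(DZ^\dagger ZD)&=\frac1q\sum_x\sum_{d\geq0}(1+d)^2\|\Lambda_x^{[d]}D\|_2^2\stackrel{(a)}{\leq}\frac1q\sum_x\sum_{d\geq0}\|D\Lambda_x^{[d]}\|_2^2\\
&\stackrel{(b)}{\leq}\frac1q\sum_x\Tr(D\Lambda_x^2D)\stackrel{(c)}{\leq}\frac3q\sum_x\Tr\omega_x=\frac3q,
\end{align*}
where (a) uses $\Lambda_x^{[d]}D=2^{-d}D\Lambda_x^{[d]}$ and $1+d\leq2^d$, (b) uses that the operators $D\Lambda_x^{[d]}$ occupy disjoint entries of $D\Lambda_x$, and (c) uses \eqref{eqLambda}. With \eqref{eqPoly} and $VV^\dagger\leq I$, we get
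\begin{align*}
\Tr(V'^\dagger D'^2V')&=\Tr\Big(V^\dagger D\big(2^{-16}Q^2+2^{32}(I-Q^2)\big)DV\Big)\leq2^{-16}M+2^{32}m^2\cdot\frac3q.
\end{align*}
We may therefore take $M_*=2^{34}m^2$.
\end{proof}

\begin{mylem}
\label{lemPGM}
Let $\omega$ have a $(T,L,M)$-frame. For every subgroup $H$ and every $0<\epsilon<1$, there is a measurement circuit for $\omega[H]$ of size $T(LM/\epsilon)^{O(1)}$ with error probability at most $2\,\mathbb P_e(\omega[H])+\epsilon$.
\end{mylem}
\begin{proof}
See Appendix \ref{appPGM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theMeasure}]
Take $V=I$, $S=0$ and $\Lambda_x=\omega_x$. By (B2), this is a $(k^{O(1)},2,2k)$-frame for $\omega$. After $O(\log k)$ applications of Lemma \ref{lemCompress}, we have a $(T_0,L_0,2M_*)$-frame with $T_0=k^{O(1)}$ and $L_0=O(\log k)$.

At each polarization step, apply Lemma \ref{lemCombine}. The weight becomes $O((2M_*)^\ell)$, which is a constant. A constant number of applications of Lemma \ref{lemCompress} brings it back to at most $2M_*$. Thus
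$$L_{j+1}\leq\ell L_j+O(1),\qquad T_{j+1}\leq O(T_j)+L_j^{O(1)}.$$
Hence $L_t=O(\ell^t\log k)$ and $T_t=(\ell^tk)^{O(1)}$. Lemma \ref{lemPGM} completes the proof.
\end{proof}

At polynomial cost, Theorem \ref{theMeasure} only reaches a polynomially small error. Lemma \ref{lemOuter} removes this restriction.

\begin{mythe}
\label{theSmall}
For Ar{\i}kan's kernel, every $s\in\{-,+\}^n$ and every subgroup $H$, there is a measurement circuit for $W^s[H]$ of size $(2^nk)^{O(1)}$ with error probability at most $3q\,a_H(W^s)^{1/4}$.
\end{mythe}
\begin{proof}
Let $N=2^n$, $\theta=(3qN)^{-2}$ and $a_t=a_H(W^{s_1\ldots s_t})$. If $a_n>\theta$, use Theorem \ref{theMeasure} with $\epsilon=\theta$. By Proposition \ref{propBasic}(i), the error is at most $3qa_n$.

Otherwise, let $t$ be the first index with $a_t\leq\theta$. We claim that $W^{s_1\ldots s_t}[H]$ has a circuit of size $(Nk)^{O(1)}$ with error at most $3qa_t$. If $t=0$, implement an optimal measurement using (B2). If $t\geq1$, Proposition \ref{propStep} gives $a_t\geq a_{t-1}^2>\theta^2$, and we use Theorem \ref{theMeasure} with $\epsilon=\theta^2$.

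Apply this circuit to every block of length $2^t$, and then apply Lemma \ref{lemOuter}. With $\Delta=\Delta(s,t)$, the error probability is at most
$$(3qNa_t)^{\Delta/2}\stackrel{(a)}{\leq}a_t^{\Delta/4}\stackrel{(b)}{\leq}a_n^{1/4},$$
where (a) uses $a_t\leq\theta$, and (b) holds because a $+$ step squares $a_H$ and a $-$ step does not decrease it.
\end{proof}

\section{Rate of polarization}

In this section and the next, all kernels are Ar{\i}kan's kernel. As in the classical analyses \cite{GX,HAU,BGNRS}, we look for a potential that contracts on average. No entropy inequality is needed, because a bounded number of $+$ steps brings any channel close to a polarized one.

\begin{mylem}
\label{lemEntry}
For every $0<\eta<\frac1{100}$, there is an integer $m=m(q,\eta)$ with the following property. For every $W$, some channel $W'$ obtained from $W$ by at most $m$ steps of type $+$ satisfies $a_H(W')\leq\eta$ and $b_H(W')\leq3\sqrt\eta$ for some subgroup $H$.
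\end{mylem}
\begin{proof}
A $+$ step squares every $F_d$ \cite[Prop.~2]{NR}. Under repeated squaring, a number lies in $(\eta,1-\eta)$ at most $1+\log_2\frac{\log\eta}{\log(1-\eta)}$ times. So within $m(q,\eta)$ steps we reach a source $\omega$ for which no $F_d$ lies in this interval. Let $H=\{d:F_d(\omega)\geq1-\eta\}$.

Put $\delta_d=\frac12\sum_x\|\omega_x-\omega_{x+d}\|_1$. Then $\delta_{d+d'}\leq\delta_d+\delta_{d'}$, and $1-F_d\leq\delta_d\leq\sqrt{1-F_d^2}$ by \cite[Sec.~9.2.3]{NC}. For $d,d'\in H$ we get $F_{d+d'}\geq1-2\sqrt{2\eta}>\eta$, so $d+d'\in H$. Thus $H$ is a subgroup, and $a_H(\omega)\leq\eta$.

If $\chi\notin H^\perp$, then $\chi$ averages to zero on $H$, so $|1-\overline{\chi(d)}|\geq1$ for some $d\in H$. Since
$$\big(1-\overline{\chi(d)}\big)\sum_x\chi(x)\omega_x=\sum_x\chi(x)(\omega_x-\omega_{x+d}),$$
we obtain $\Phi_\chi(\omega)\leq2\delta_d\leq2\sqrt{2\eta}\leq3\sqrt\eta$.
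\end{proof}

\begin{mythe}
\label{theRate}
For every $0<\beta<\frac12$ there is $\gamma=\gamma(q,\beta)>0$ such that the following holds for every $W$. For all but a fraction $O(2^{-\gamma n})$ of the strings $s\in\{-,+\}^n$, there is a subgroup $H$ with
$$a_H(W^s)\leq2^{-2^{\beta n}}\quad\text{and}\quad b_H(W^s)\leq2^{-2^{\beta n}}.$$
\end{mythe}
\begin{proof}
Let $W_t$ be the channel after $t$ independent uniform steps. Choose $\alpha\in(0,1)$ with $q^\alpha=\frac32$, and define
$$\Psi(W)=\min\Big\{\tfrac14,\ \min_H\big(a_H(W)^\alpha+b_H(W)^\alpha\big)\Big\}.$$
If $y^\alpha\leq\frac14$, then $\frac12\big((qy)^\alpha+y^{2\alpha}\big)\leq\frac78y^\alpha$. By Proposition \ref{propStep}, $\mathbb E\Psi(W_1)\leq\frac78\Psi(W)$ whenever $\Psi(W)<\frac14$. In particular, $\Psi(W_t)$ is a supermartingale.

Choose $\eta<\frac1{100}$ with $\eta^\alpha+(3\sqrt\eta)^\alpha\leq\frac18$, and let $m\geq2$ be as in Lemma \ref{lemEntry}. If $\Psi(W)=\frac14$, there is $j\leq m$ such that $\Psi(W_j)\leq\frac18$ with probability at least $2^{-m}$. In both cases, the supermartingale property gives
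$$\mathbb E\Psi(W_m)\leq(1-2^{-m-1})\Psi(W).$$
Hence $\mathbb E\Psi(W_t)=O(4^{-ct})$ for some $c=c(q)>0$. By Markov's inequality, except with probability $O(2^{-ct})$, there is a subgroup $H$ with $a_H(W_t),b_H(W_t)\leq2^{-ct}$.

Take $t=\lfloor(\frac12-\beta)n\rfloor$, and condition on such a $W_t$ and $H$. Let $y_j=-\log_2a_H(W_{t+j})$. At each step, $y_j$ at least doubles for one of the two signs, and it drops by at most $\log_2q$ for the other. If $w_j$ counts the doubling signs among the first $j$ steps, then
$$2^{-w_j}y_j\geq ct-(\log_2q)\sum_{i\geq1}2^{-w_i}.$$
Let $J=\lfloor ct/(2\log_2q)\rfloor$. Since $\mathbb E2^{-w_i}=(3/4)^i$, the sum is at most $J+1$ except with probability $3(3/4)^J$. The right side is then at least $1$ for large $n$. By Hoeffding's inequality, $w_{n-t}\geq\beta n$ except with probability $2^{-\Omega(n)}$. Outside these events, $y_{n-t}\geq2^{\beta n}$. The same argument applies to $b_H$, with the signs exchanged.
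\end{proof}

\section{Polar code construction}

\subsection{Encoder}

We use the codes of \cite{NR}. A code is specified by a subgroup $H_s$ for each $s\in\{-,+\}^n$, together with a map $f_s$ that selects one element from each coset of $H_s$. A message consists of one coset for each $s$. The encoder sets $U^s$ to the selected element and computes $U^\emptyset$ in $O(N\log N)$ operations. The rate is $R=\frac1N\sum_s\log|G/H_s|$.

We choose the maps $f_s$ independently and uniformly. For a uniform message, the channel inputs are then independent and uniform. Any bound on the error probability averaged over the maps holds for at least one fixed choice of them.

\subsection{Quantum successive cancellation decoder}

The decoder treats the strings $s$ in order. At stage $s$, it gently runs the circuit of Theorem \ref{theSmall} for $W^s[H_s]$, using its earlier decisions as the classical part of the input. It then applies $f_s$ to the answer.

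Until its first error, the decoder behaves as if it were given the true earlier symbols. Hence \eqref{eqUnion} proves the following.

\begin{mythe}
\label{theAny}
For every choice of the subgroups $H_s$, there is a decoder of size $(Nk)^{O(1)}$ whose average error probability is at most $12q\sum_sa_{H_s}(W^s)^{1/4}$.
\end{mythe}

The subgroups chosen in \cite[Sec.~VII]{NR} satisfy $a_{H_s}(W^s)\leq q\,2^{-N^{\beta'}}$ with $\beta<\beta'<\frac12$, by the first lemma of \cite[App.~E]{NR}. So for large $N$, those codes have decoders of polynomial size with average error probability less than $2^{-N^\beta}$.

\subsection{Performance with a nearly linear decoder}

We now choose the subgroups so that measurements can be shared between different strings $s$. Fix $0<\beta<\frac12$ and $0<\delta\leq\frac12$. Let $c_1$ be a large constant, let $c$ be a constant that is large in terms of $c_1$, and suppose that $N=2^n\geq\delta^{-c}$. Let $t$ be the least integer with
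$$2^t\geq(\delta^{-1}\log N)^{c_1}.$$
For large $c$ we have $t\leq(\frac12-\beta)n$. Put $\epsilon_t=2^{-2^{t/3}}$. Let $\mathcal E$ be the set of strings $r\in\{-,+\}^t$ that have a subgroup $H_r$ with $a_{H_r}(W^r),b_{H_r}(W^r)\leq\epsilon_t$. For a string $s$ of length $n$ with prefix $r$, define
$$H_s=\begin{cases}H_r&\text{if }r\in\mathcal E\text{ and }\Delta(s,t)\geq2N^\beta,\\ G&\text{otherwise.}\end{cases}$$

We first bound the rate. By Theorem \ref{theRate}, $\mathcal E$ misses a fraction $O(2^{-\Omega(t)})$ of the strings $r$. For $r\in\mathcal E$, Proposition \ref{propBasic}(iii) gives $I(W^r)\leq\log|G/H_r|+O(\sqrt{\epsilon_t})$. Moreover, $\log_2\Delta(s,t)$ is the number of $+$ signs among the last $n-t$ signs of $s$. By Hoeffding's inequality, the condition on $\Delta(s,t)$ fails for a fraction $N^{-\Omega(1)}$ of the suffixes. Since the average of $I(W^r)$ is $I(W)$, our choice of $c_1$ and $c$ gives
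$$R\geq I(W)-O\big(2^{-\Omega(t)}+\sqrt{\epsilon_t}+N^{-\Omega(1)}\big)>I(W)-\delta.$$

The decoder treats the prefixes $r$ in order. If $r\notin\mathcal E$, all symbols with this prefix are frozen. If $r\in\mathcal E$, it gently runs the circuit of Theorem \ref{theSmall} for $W^r[H_r]$ once on each block of length $2^t$. It then decodes all unfrozen symbols with prefix $r$ by Lemma \ref{lemOuter}. In total it runs at most $N$ circuits of size $(2^tk)^{O(1)}$, and it performs $O(N\log N)$ operations on integers of $O(\log N)$ bits.

To bound the error, we may again assume that every stage is given the true earlier symbols. The measurements on a block then depend only on the inputs of that block, so different blocks behave independently. By \eqref{eqUnion}, the probability that a given block ever returns a wrong answer is at most
$$12q\,2^t\epsilon_t^{1/4}\leq N^{-2}.$$
By Lemma \ref{lemOuter}, each unfrozen symbol is wrong with probability at most $N^{-N^\beta}$. The total error probability is at most $N^{1-N^\beta}<2^{-N^\beta}$. We have proved our main result.

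\begin{mythe}
\label{theMain}
For every $q\geq2$ and $0<\beta<\frac12$, there is a constant $c$ with the following property. Let $W$ be any cq-channel with output dimension $k$, whose input alphabet is an Abelian group of order $q$. For every $0<\delta\leq\frac12$ and every $N=2^n\geq\delta^{-c}$, there is a polar code of blocklength $N$ based on the group operation such that:
\begin{itemize}
\item The rate exceeds $I(W)-\delta$.
\item The encoder uses $O(N\log N)$ operations.
\item The decoder is a quantum circuit with at most $N(k\delta^{-1}\log N)^c$ gates.
\item The probability of error is less than $2^{-N^\beta}$.
\end{itemize}
\end{mythe}

\section{Polar codes with large kernels}

Theorem \ref{theMeasure} allows a different kernel at every node. This lets us carry the construction of Wang and Duursma \cite{WD} over to cq-channels. From \cite{GRY,WD} we take the use of random kernels adapted to each synthetic channel. As in \cite{WD}, we pad the alphabet and use the input shaping of Honda and Yamamoto \cite{HY}. Shaping for cq-channels was considered in \cite{Hirche}.

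\begin{mythe}
\label{theLarge}
Fix an input alphabet and $\beta,\gamma>0$ with $\beta+2\gamma<1$. There are constants $\ell,c,n_0$ such that, for every cq-channel $W$ on this alphabet and every $N=\ell^n$ with $n\geq n_0$, there is a polar code of blocklength $N$ with rate at least $C(W)-N^{-\gamma}$ and error probability at most $2^{-N^\beta}$. Its decoder has at most $(Nk)^c$ gates. Its encoder uses $O(N\log N)$ arithmetic operations on integers of $O(N\log N)$ bits.
\end{mythe}

The range of exponents is optimal up to its boundary. Indeed, if $W$ has positive dispersion and $0<\gamma<\frac12$, every sequence of codes of rate at least $C(W)-N^{-\gamma}$ has error probability at least $\exp(-O_W(N^{1-2\gamma}))$ \cite{CTT,CH}.

By repeating an input letter, we may assume that $G=\mathbb F_q$ with $q$ prime. With $a,b$ as in Proposition \ref{propStep}(ii), define
$$y(\omega)=-\log\min\{a(\omega),b(\omega)\}\in[0,\infty],\qquad\varphi(\omega)=\min\{1,y(\omega)^{-1/2}\}.$$

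\begin{mylem}
\label{lemKernel}
There is a constant $C$, depending only on $q$, such that the following holds with $\lambda=C\ell^{-1/2}\log^2\ell$. For any two sources, there is a kernel $K$ that satisfies
$$\frac1\ell\sum_i\Delta_i(K)^{-1/2}\leq\lambda,\qquad\frac1\ell\sum_i\Delta_i^\perp(K)^{-1/2}\leq\lambda,\qquad\frac1\ell\sum_i\varphi(\omega^{(i)})\leq\lambda\varphi(\omega),$$
where $\omega$ is either of the two sources.
\end{mylem}
\begin{proof}
See Appendix \ref{appKernel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theLarge}]
Choose $\beta'>\beta$ and $\gamma'>\gamma$ with $\beta'+2\gamma'<1$. Choose $\ell$ so large that $\lambda<\ell^{-\gamma'-\beta'/2}$. Round an optimal input distribution to a distribution $p$ whose values are multiples of $N^{-2}$. By the continuity bound \eqref{eqAFW} of Appendix \ref{appBasic}, this changes the mutual information by $O(1/N)$. Consider the source $\omega_x=p(x)\rho_x$ and the source $\pi_x=p(x)$, which has a trivial output. At each node $r$, choose $K_r$ by applying Lemma \ref{lemKernel} to $\omega^r$ and $\pi^r$.

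\emph{Polarization.} Let $\theta=(2q\ell)^{-2n}$ and $Y=\log(1/\theta)$. For a uniform string $s$ of length $n$, let $\tau$ be the first depth at which $a$ or $b$ is at most $\theta$, with $\tau=\infty$ if there is none. Call $s$ \emph{reliable} if $a\leq\theta$ at depth $\tau$ and $\Delta(s,\tau)\geq N^{\beta'}$. Call it \emph{noisy} if $b\leq\theta$ at depth $\tau$ and $\Delta^\perp(s,\tau)\geq N^{\beta'}$. These notions are defined separately for $\omega$ and $\pi$.

The expectation of $\varphi$ at depth $t$ is at most $\lambda^t$, so $\mathbb P(\tau>t)\leq\sqrt Y\lambda^t$. Given the first $t$ letters of $s$, the expectations of $\Delta(s,t)^{-1/2}$ and $\Delta^\perp(s,t)^{-1/2}$ are at most $\lambda^{n-t}$. Apply Markov's inequality and sum over the values of $\tau$. For large $n$, the fraction of strings that are neither reliable nor noisy is at most
$$(n+2)\sqrt Y\lambda^{n-1}N^{\beta'/2}\leq N^{-\gamma'}.$$

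Put $\epsilon=2^{-N^{\beta'}}$. By iterating Proposition \ref{propStep}(ii), a reliable string has $a\leq((2q\ell)^n\theta)^{\Delta(s,\tau)}\leq\epsilon$ at depth $n$. Likewise, a noisy string has $b\leq\epsilon$.

If $s$ is reliable for $\omega$, Theorem \ref{theMeasure} gives a circuit at depth $\tau$ with error at most $3q\theta$. Since $3qN\theta\leq\frac14$, Lemma \ref{lemOuter} turns it into a circuit for $\omega^s$ of size $(Nk)^{O(1)}$ with error at most $\epsilon$.

\emph{Rate.} Let $\mathcal A$ be the set of strings that are reliable for $\omega$ and noisy for $\pi$. We have
$$I(X;B)=\frac1N\sum_s\big(h(\pi^s)-h(\omega^s)\big),$$
and each term is at most $\log q$. Apart from at most $2N^{1-\gamma'}$ exceptions, a string outside $\mathcal A$ is noisy for $\omega$ or reliable for $\pi$. Its term is then $O(\sqrt\epsilon)$, by Proposition \ref{propBasic} and Fano's inequality. So for large $n$,
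$$\frac{|\mathcal A|}N\log q\geq C(W)-N^{-\gamma}.$$

\emph{Encoding and decoding.} Let $P$ be the distribution of $(U^s)_s$ when the inputs are independent with distribution $p$. For $s\in\mathcal A$, the encoder sets $u^s$ to a message symbol. For $s\notin\mathcal A$, it samples $u^s$ from $P(\cdot\,|\,u^{<s})$ by comparing the cumulative probabilities with an $N$-bit seed that is also known to the receiver. Any fixed rule may be used on histories of probability zero. The conditional probabilities are computed exactly by the classical successive cancellation recursion, within the stated complexity. The decoder repeats the encoder's computation for $s\notin\mathcal A$, and it gently runs the above circuit for $s\in\mathcal A$.

Let $P'$ be the distribution of $(u^s)_s$ for a uniform message and independent uniform seeds. Replacing the conditional distributions one at a time gives
$$\|P-P'\|_1\leq\sum_s\mathbb E_P\big\|P(\cdot\,|\,U^{<s})-P'(\cdot\,|\,U^{<s})\big\|_1\leq Nq(\epsilon+2^{1-N}),$$
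where Proposition \ref{propBasic}(iii) is applied to $\pi^s$ for $s\in\mathcal A$. Given $u=(u^s)_s$, let $e(u)$ be the probability that some measurement errs when all of them receive the true earlier symbols. This function does not depend on the seeds, and $\mathbb E_Pe\leq4N\epsilon$ by \eqref{eqUnion}. The average error probability is thus at most $\mathbb E_{P'}e=O(N\epsilon)$, which is below $2^{-N^\beta}$ for large $n$. Some fixed choice of the seeds does at least as well.
\end{proof}

\section{Conclusion}

Polar codes approach the symmetric Holevo information of every cq-channel with blocklength, encoding cost and decoding cost all polynomial in the inverse gap. With large kernels, they attain every pair of exponents strictly inside the optimal region at the Holevo capacity, still with a decoder of polynomial size.

We have not optimized the degrees of the polynomials, and our proofs make them very large. We do not know whether the decoder of Theorem \ref{theLarge} can be made nearly linear. Finally, the circuits are explicit once the kernels, the frozen data and the depths at which to measure are given, but we have only proved that good choices of these exist. Finding them in classical polynomial time is left open.

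\appendices

\section{Proof of Proposition \ref{propBasic}}
\label{appBasic}

(i) Barnum and Knill \cite{BK} showed that $\mathbb P_e(\omega)\leq\sum_{x\neq x'}F(\omega_x,\omega_{x'})$ for every source. Apply this to $\omega[H]$. By subadditivity of the fidelity, the bound is at most $\sum_{d\notin H}F_d(\omega)$.

(ii) Let $P(x,z)$ be the joint distribution of the input and an optimal guess. Measurement does not decrease the fidelity, so $F_d\leq\sum_{x,z}\sqrt{P(x,z)P(x+d,z)}$. If $d\neq0$, every term has $z\neq x$ or $z\neq x+d$. By the Cauchy--Schwarz inequality, each of these two groups contributes at most $\sqrt{\mathbb P_e(\omega)}$.

(iii) Fourier inversion gives
$$\omega_x-\overline\omega_x=\frac1q\sum_{\chi\notin H^\perp}\overline{\chi(x)}\sum_{x'}\chi(x')\omega_{x'},$$
which proves the first inequality. Since $\overline\omega$ is constant on cosets, $h(\overline\omega)\geq\log|H|$. Finally, two sources at trace distance $\epsilon$ satisfy the Alicki--Fannes--Winter bound \cite{Winter}
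\begin{equation}
\label{eqAFW}
|h(\omega)-h(\omega')|\leq2\epsilon\log q+(1+\epsilon)h_2\Big(\frac\epsilon{1+\epsilon}\Big)=O(\sqrt\epsilon),
\end{equation}
where $h_2$ is the binary entropy.

\section{Proof of Proposition \ref{propStep}}
\label{appStep}

We first prove two inequalities whose classical versions appear in \cite{WD}. The fidelity is additive over $u_{<i}$, subadditive over $u_{>i}$ and multiplicative over the $\ell$ factors. Therefore
\begin{equation}
\label{eqF}
F_d(\omega^{(i)})\leq\sum_{\substack{v:\,v_{<i}=0,\\ v_i=d}}\ \sum_{x\in G^\ell}\prod_jF(\omega_{x_j},\omega_{x_j+(Kv)_j})=\sum_{\substack{v:\,v_{<i}=0,\\ v_i=d}}\prod_jF_{(Kv)_j}(\omega).
\end{equation}
Next, $\Phi_\chi(\omega^{(i)})=\sum_{u_{<i}}\|A(u_{<i})\|_1$, where $A(u_{<i})=\sum_{u_{\geq i}}\chi(u_i)\bigotimes_j\omega_{(Ku)_j}$. By Fourier inversion, $\sum_z\|A(z)\|_1\leq\sum_\psi\|\sum_z\psi(z)A(z)\|_1$, where $\psi$ runs over the characters of $G^{i-1}$. Each of these Fourier coefficients is a tensor product. Hence
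\begin{equation}
\label{eqPhi}
\Phi_\chi(\omega^{(i)})\leq\sum_{\psi:\,\psi_i=\chi,\ \psi_{>i}=1}\prod_j\Phi_{(\psi\circ K^{-1})_j}(\omega).
\end{equation}

(i) The relations $F_d(W^+)=F_d(W)^2$ and $F_d(W^-)\geq F_d(W)$ are in \cite[Prop.~2]{NR}. From \eqref{eqF} and \eqref{eqPhi} we get
$$F_d(W^-)\leq\sum_vF_{d+v}F_v,\qquad\Phi_\chi(W^-)\leq\Phi_\chi\Phi_{\overline\chi},\qquad\Phi_\chi(W^+)\leq\sum_\psi\Phi_\psi\Phi_{\overline\psi\chi}.$$
If $d\notin H$, then $v$ or $d+v$ is outside $H$. If $\chi\notin H^\perp$, then $\psi$ or $\overline\psi\chi$ is outside $H^\perp$. The claims follow.

(ii) We may assume that $2q\ell a(\omega)<1$. There are at most $(q\ell)^w$ vectors of Hamming weight $w$, so \eqref{eqF} gives
$$a(\omega^{(i)})\leq\sum_{w\geq\Delta_i}(q\ell a(\omega))^w\leq(2q\ell a(\omega))^{\Delta_i}.$$
The bound on $b$ follows from \eqref{eqPhi} in the same way.

\section{Proof of Lemma \ref{lemCombine}}
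\label{appCombine}

Let $\Lambda$ and $\Lambda'$ be Hermitian operators on two labelled registers, with labels of size $O(L)$. Give the product register the sum of the labels. Then $(\Lambda\otimes\Lambda')^{[d]}=\sum_{i+j=d}\Lambda^{[i]}\otimes\Lambda'^{[j]}$. We split $Z(\Lambda\otimes\Lambda')$ into three parts according to the signs of the two indices. Registers are reordered as needed, and identity factors are omitted.

The part in which both indices are nonnegative is $E_1\big(Z(\Lambda)\otimes Z(\Lambda')\big)$, where
$$E_1=\sum_{i,j\geq0}\frac{1+i+j}{(1+i)(1+j)}\ket{i+j}\bra{i,j}.$$
The rows of $E_1$ have disjoint supports, and each entry is at most $\frac1{1+i}+\frac1{1+j}$. Hence $\|E_1\|\leq2\pi/\sqrt6<3$.

The part in which the second index is negative is
$$\sum_{i\geq j\geq1}(1+i-j)\ket{i-j}\otimes\Lambda^{[i]}\otimes(\Lambda'^{[j]})^\dagger=Z(\Lambda')^\dagger E_2Z(\Lambda),$$
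where
$$E_2=\sum_{i\geq j\geq1}\frac{1+i-j}{(1+i)(1+j)}\ket{i-j,j}\bra i$$
and $Z(\Lambda')^\dagger$ acts on the register $\ket j$ and the second system. The columns of $E_2$ have disjoint supports and norms less than $1$, so $\|E_2\|\leq1$. The part in which the first index is negative is symmetric.

By (B1) and (B2), if $Z(\Lambda)$ and $Z(\Lambda')$ have cost $T$, then $\frac15Z(\Lambda\otimes\Lambda')$ has cost $O(T)+L^{O(1)}$.

For $\omega^{(i)}$, take the isometry $I\otimes V^{\otimes\ell}$, the sum of the $\ell$ labels, and the operators
$$\Lambda_z^{(i)}=\sum_{u:\,u_i=z}\ket{u_{<i}}\bra{u_{<i}}\otimes\bigotimes_j\Lambda_{(Ku)_j}.$$
The frame identity follows from \eqref{eqChild}, and the weight is at most $(2q)^\ell M^\ell$. Since $Z$ is linear, $(5q)^{-\ell}Z(\Lambda_z^{(i)})$ has cost $O(T)+L^{O(1)}$.

Let $g$ be the least integer with $4^g\geq(5q)^\ell$. Subtract $g$ from all labels and divide each $\Lambda_z^{(i)}$ by $4^g$. This preserves the frame identity, gives the required cost, and multiplies the weight by the constant $4^g$.

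\section{Proof of Lemma \ref{lemPGM}}
\label{appPGM}

For a coset $z\in G/H$, put $\Lambda_z=\sum_{x\in z}\Lambda_x$. Add an outcome $\perp$ with $\Lambda_\perp=\kappa I$, where $\kappa=\epsilon/(2M)$. Let $\Lambda$ be the sum of all these operators, so that $\kappa I\leq\Lambda\leq4qI$. Put $\sigma=D\Lambda D$ and
$$J=\sum_z\ket z\otimes\Lambda_z^{1/2}D\sigma^{-1/2},$$
where the sum includes $\perp$. Then $J^\dagger J=I$. We apply $JV$ and read $z$.

\emph{Error probability.} We use an inequality for the pretty good measurement \cite{BK,Cheng}, whose short proof we include. Fix a coset $z$, and put $A=D\Lambda_zD$. The outcome $z$ has POVM element $\Pi=\sigma^{-1/2}A\sigma^{-1/2}$. The form $\langle X,Y\rangle=\Tr(\sigma^{1/2}X\sigma^{1/2}Y)$ is an inner product on Hermitian operators, and it is nonnegative when $X,Y\geq0$. For every $0\leq Q\leq I$,
\begin{align*}
\Tr\big(A(I-Q)\big)+\Tr\big((\sigma-A)Q\big)&=\langle\Pi,I-\Pi\rangle+\langle Q,I-Q\rangle+\langle\Pi-Q,\Pi-Q\rangle\\
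&\geq\Tr\big(A(I-\Pi)\big).
\end{align*}
Take $Q=VQ_zV^\dagger$, where $(Q_z)$ is an optimal POVM for $\omega[H]$, and sum over the cosets. The error probability is at most
$$2\,\mathbb P_e(\omega[H])+\kappa\Tr(V^\dagger D^2V)\leq2\,\mathbb P_e(\omega[H])+\frac\epsilon2.$$

\emph{Implementation.} For real $\tau$, define
$$A_\tau=D(D^2+e^{2\tau})^{-1/2},\qquad B_\tau=e^\tau(D^2+e^{2\tau})^{-1/2},\qquad\Gamma_\tau=A_\tau\Lambda A_\tau+B_\tau^2.$$
Since $A_\tau^2+B_\tau^2=I$, we have $\kappa I\leq\Gamma_\tau\leq4qI$. The contractions $A_\tau$ and $B_\tau$ are functions of the label. So by \eqref{eqLambda}, the operators $A_\tau$, $B_\tau$ and $\Gamma_\tau/(5q)$ have cost $O(T)+L^{O(1)}$. Substituting $y=e^\tau$ gives
$$D\sigma^{-1/2}=\frac2\pi\int_0^\infty D(\sigma+y^2)^{-1}dy=\frac2\pi\int_{-\infty}^\infty A_\tau\Gamma_\tau^{-1}B_\tau\,d\tau.$$
The last integrand has norm at most $\kappa^{-1}\min\{1,2^Le^{-|\tau|}\}$, and its derivative has norm $O(\kappa^{-2})$. To accuracy $\eta$, the integral can thus be replaced by a Riemann sum with $(L/\kappa\eta)^{O(1)}$ terms over a range $|\tau|=O(L+\log\frac1{\kappa\eta})$.

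We approximate $\kappa\Gamma_\tau^{-1}$ by (B3), using an odd Lipschitz function equal to $\kappa/(5qy)$ for $y\geq\kappa/(5q)$. We approximate $(\Lambda_z/3q)^{1/2}$ in the same way, using the odd extension of $\min\{\sqrt y,y/\eta'\}$, which is within $\eta'$ of $\sqrt y$. All the required accuracies and Lipschitz constants are polynomial in $L/\kappa\eta$ or its inverse. By (B1), for $\eta=\epsilon/12$ there are an operator $J'$ and a number $1\leq\alpha\leq(LM/\epsilon)^{O(1)}$ such that $\|J'-J\|\leq\eta$ and $J'/\alpha$ has cost $T(LM/\epsilon)^{O(1)}$.

All singular values of $J'$ lie in $[1-\eta,1+\eta]$. The odd extension of $\min\{1,2\alpha y\}$ therefore maps $J'/\alpha$ to its polar isometry, which is within $2\eta$ of $J$. A last use of (B3) gives an operator of cost $T(LM/\epsilon)^{O(1)}$ within $3\eta$ of $J$. We run its circuit in place of $J$, and we count nonzero ancillas as an error. The probability of success decreases by at most $6\eta=\epsilon/2$.

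\section{Proof of Lemma \ref{lemKernel}}
\label{appKernel}

In this appendix, constants depend only on $q$. Choose $K$ uniformly among the invertible matrices.

\emph{Distances.} For fixed $x\neq0$, the first $i-1$ coordinates of $K^{-1}x$ vanish with probability at most $q^{-(i-1)}$. Thus $\mathbb P(\Delta_i\leq w)\leq(q\ell)^wq^{-(i-1)}$. Taking $w=(i-1)/(2\log_q(q\ell))$ gives $\mathbb E\Delta_i^{-1/2}=O(\sqrt{\log\ell/i})$. The same argument applies to $\Delta_i^\perp$, with $\ell-i$ in place of $i-1$. So the first two averages in the lemma have expectation $O(\sqrt{\log\ell/\ell})$.

\emph{Hashing.} The map $g$ that sends $x$ to the first $m$ coordinates of $K^{-1}x$ is a two-universal hash function. We use three known facts about the smooth entropies of $\ell$ copies of a source. None of them depends on the dimension of $B$.
\begin{itemize}
\item If $\ell\geq C_0\log(2/\epsilon)$, then $H_{\min}^\epsilon(X^\ell|B^\ell)\geq\ell h(\omega)-C_0\sqrt{\ell\log(2/\epsilon)}$ and $H_{\max}^\epsilon(X^\ell|B^\ell)\leq\ell h(\omega)+C_0\sqrt{\ell\log(2/\epsilon)}$, for a constant $C_0$ \cite{TCR}.
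\item If $m\log q\geq H_{\max}^\epsilon+2\log(1/\epsilon)+C_0$, then $X^\ell$ can be recovered from $g(X^\ell)$ and $B^\ell$ with error $O(\epsilon)$, on average over $g$ \cite{RR}.
\item If $m\log q\leq H_{\min}^\epsilon-2\log(1/\epsilon)$, then $g(X^\ell)$ is within trace distance $O(\epsilon)$ of being uniform and independent of $B^\ell$, on average over $g$ \cite{TSSR}.
\end{itemize}
Let $j=|i-\ell h(\omega)/\log q|\leq\ell$, and put $\epsilon=e^{-cj^2/\ell}$ for a small constant $c>0$. Suppose that $j\geq C_1\sqrt\ell$ for a large constant $C_1$. If $i>\ell h(\omega)/\log q$, the second fact applies with $m=i-1$. Proposition \ref{propBasic}(ii) then gives $\mathbb Ea(\omega^{(i)})=O(\sqrt\epsilon)$. Otherwise the third fact applies with $m=i$. Since nontrivial characters sum to zero, it gives $\mathbb Eb(\omega^{(i)})=O(\epsilon)$.

In both cases, Markov's inequality shows that $y(\omega^{(i)})\geq cj^2/(4\ell)$ except with probability $O(\epsilon^{1/4})$. Hence $\mathbb E\varphi(\omega^{(i)})=O(\min\{1,\sqrt\ell/j\})$, and this bound is trivial when $j<C_1\sqrt\ell$. Its average over $i$ is $O(\ell^{-1/2}\log\ell)$.

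\emph{Choice of the kernel.} Add the two distance averages and the averages of $\varphi(\omega^{(i)})$ for the two sources. There is a kernel for which this sum is $O(\ell^{-1/2}\log\ell)$. It satisfies the first two claims.

Put $y_0=2\log(2q\ell)$. If $y(\omega)<y_0$, then $\varphi(\omega)\geq y_0^{-1/2}$, and the third claim follows from the bound on the sum. If $y(\omega)\geq y_0$ and $a(\omega)\leq b(\omega)$, Proposition \ref{propStep}(ii) gives $y(\omega^{(i)})\geq\Delta_iy(\omega)/2$. Then $\varphi(\omega^{(i)})\leq\sqrt2\,\Delta_i^{-1/2}\varphi(\omega)$, and the third claim follows from the bound on the distance average. The case $b(\omega)<a(\omega)$ is the same, with $\Delta_i^\perp$.

\end{document}
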